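\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\var}{\operatorname{var}}

\begin{document}

\title{The Central Limit Theorem for the information function of random walks on linear groups and groups with rapid decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a random walk $w_n$ with step distribution $\mu$ on a countable group, the information $-\log\mu^{*n}(w_n)$ grows linearly at the rate of the asymptotic entropy. We prove a Central Limit Theorem for this quantity for every finitely supported walk that generates a completely reducible subgroup of $GL_d(\mathbb C)$, discrete or not, or a group with the rapid decay property. No hyperbolicity and no symmetry are assumed, so that $SL_d(\mathbb Z)$ is included. For non-degenerate walks on non-amenable groups of either kind the variance is positive and the error is $O(n^{-\kappa})$ for all $\kappa<\frac12$. We also prove an almost sure invariance principle, and we show that random walks on random lifts of a weighted graph have a Gaussian cutoff profile.
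\end{abstract}

\section{Introduction}

Let $\mu$ be a finitely supported probability measure on a group, let $g_1,g_2,\dots$ be independent with law $\mu$, and denote by $\mu_n$ the law of $w_n=g_1\cdots g_n$. The {\em information function} of the walk is $I_n=-\log\mu_n(w_n)$. Derriennic~\cite{De} and Kaimanovich and Vershik~\cite{KV} proved the counterpart of the Shannon--McMillan--Breiman theorem in this setting:
$$
\lim_{n\to\infty}\frac{I_n}{n}=h
$$
almost surely, where $h$ is the asymptotic entropy. The problem addressed here is to determine the fluctuations of $I_n$ around $nh$.

On a non-amenable group $I_n$ stays close to the Green distance from the identity to $w_n$, an observation that goes back to~\cite{BP,BHM}. The problem is therefore solved wherever a Central Limit Theorem (CLT) for the Green distance is available. Such theorems are due to Ledrappier~\cite{Le} for free groups, to Bj\"orklund~\cite{Bj} for symmetric walks on hyperbolic groups, and to Mathieu and Sisto~\cite{MS} for symmetric walks on acylindrically hyperbolic groups. All of them use negative curvature to control the Green function. For linear groups there is a well developed limit theory for the norm $\log\|w_n\|$ (see~\cite{BQ}), but the norm of a matrix does not determine the probability of reaching it. To our knowledge the problem has been open for $SL_3(\mathbb Z)$, and for higher rank lattices in general, apart from special walks that can be computed explicitly.

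The same fluctuations should determine how a walk on a large finite quotient reaches equilibrium. For simple random walk the profile is Gaussian on random regular graphs~\cite{LS} and on Ramanujan graphs~\cite{LP}. In these cases $\mu_n$ is a radial function on a tree. For random $N$-lifts of a general weighted graph, Bordenave and Lacoin~\cite{BL} and Conchon-Kerjan~\cite{CK} established cutoff at time $h^{-1}\log N$. The latter paper also bounds the window by $O(\sqrt{\log N})$ and gives a Gaussian lower bound, but leaves the profile open.

We prove the CLT for all finitely supported walks on completely reducible complex linear groups and on groups with rapid decay (Theorem~\ref{CLT}). Complete reducibility cannot be omitted, even in $GL_2$. We then determine the profile for random lifts (Theorem~\ref{cutoff}).

The strategy is taken from Haydn~\cite{Hay}, who treated the information function of a mixing measure without approximating it by an ergodic sum. He showed that the information of two blocks is additive up to an error with small moments, and iterated this over dyadic scales. Almost additivity is also the basis of~\cite{MS}; see~\cite{CGS} for a recent application. For a random walk the error is the information needed to recover the factor $w_m$ from the product $w_{m+n}$. Our main task is to bound it by a power of $\log m$ (Proposition~\ref{defect}). This is a quantitative form of the estimates by which Kaimanovich~\cite{Ka} identifies Poisson boundaries. For linear groups we recover the factor from the Gauss decomposition of the product, read in many absolute values at once. The use of such families of absolute values goes back to Tits and to~\cite{GHW}. Links between rapid decay and entropy appear in~\cite{BL,ALSW}.

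Section~2 contains the statements and examples. In Section~3 we prove almost additivity and deduce the existence and positivity of the variance. Sections~4, 5 and~6 treat the CLT, the invariance principle and random lifts. An arithmetic lemma is proved in the Appendix.

\section{Main results}

Throughout, $S$ is the finite support of $\mu$ and $\Gamma$ is the group generated by $S$, with identity $e$. We put
$$
H_n=\EE I_n,\qquad J_n=I_n-H_n,\qquad \sigma_n^2=\EE J_n^2,
$$
so that $h=\lim H_n/n$. The standard normal distribution function is $\Phi$.

\subsection{Groups and lifts}\label{setting}

We consider two classes of groups.
\begin{itemize}
\item[(L)] $\Gamma\subset GL_d(\mathbb C)$, and $\mathbb C^d$ is a direct sum of irreducible $\Gamma$-invariant subspaces.
\item[(RD)] $\Gamma$ has {\em rapid decay}: there is a constant $C$ such that $\|a*a'\|_2\le C(1+R)^C\|a\|_2\|a'\|_2$ for all $a,a'\in\ell^2(\Gamma)$ with $a$ supported on words of length at most $R$.
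\end{itemize}

To describe lifts, let $\mathbb F$ be a free group of finite rank at least two and let $B$ be a finite set. Let $\mu_{uv}$, $u,v\in B$, be finitely supported non-negative functions on $\mathbb F$. We assume that $P_{uv}=\sum_g\mu_{uv}(g)$ is an irreducible aperiodic stochastic matrix, with stationary vector $\pi$. The {\em covering walk} $(u_n,w_n)$ on $B\times\mathbb F$ moves from $(u,x)$ to $(v,xg)$ with probability $\mu_{uv}(g)$. It starts with $u_0\sim\pi$ and $w_0=e$. If $\mu^{(n)}_{uv}$ are its $n$-step weights, its information function is $I_n=-\log\mu^{(n)}_{u_0u_n}(w_n)$, and $H_n,J_n,\sigma_n,h$ are defined as before.

Now let the generators of $\mathbb F$ act on the right on $\{1,\dots,N\}$ by independent uniform permutations. The same rule defines a Markov chain on $B\times\{1,\dots,N\}$, the {\em random $N$-lift}. It preserves the product of $\pi$ and the uniform measure. We write $d_x(t)$ for the total variation distance to this measure after $t$ steps from the state $x$, and $t_x(\varepsilon)=\min\{t:d_x(t)\le\varepsilon\}$. The usual random lift of a weighted graph is the case of one generator for each edge.

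\subsection{Results}

\begin{theorem}\label{CLT}
Let $\mu$ be finitely supported and assume that $\Gamma$ satisfies {\rm(L)} or {\rm(RD)}.

\noindent{\bf (I)} The limit $\sigma^2=\lim_n\sigma_n^2/n$ exists and is finite, and $(I_n-nh)/\sqrt n$ converges in distribution to the centred normal law with variance $\sigma^2$.

\noindent{\bf (II)} If $h>0$ and $\alpha=\mu_r(e)>0$ for some $r\ge1$, then
$$
\sigma^2\ge\frac{r\alpha}{1-\alpha}\,h^2 .
$$
In particular $\sigma>0$ if $\Gamma$ is non-amenable and $S$ generates it as a semigroup.

\noindent{\bf (III)} If $\sigma>0$, then for every $\kappa<\frac12$
$$
\sup_t\left|\PP\left(\frac{I_n-nh}{\sigma\sqrt n}\le t\right)-\Phi(t)\right|=O(n^{-\kappa}).
$$
\end{theorem}

\begin{theorem}\label{ASIP}
In the situation of Theorem~\ref{CLT} the walk can be defined on one probability space with a standard Brownian motion $W$ so that, for every $\gamma>\frac5{12}$, almost surely
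$$
I_n=nh+W(\sigma^2n)+O(n^\gamma).
$$
\end{theorem}

\noindent For $\sigma>0$ this implies the weak invariance principle and the law of the iterated logarithm. The results carry over to the Green distance $\log G(e)-\log G(x)$, where $G=\sum_{k\ge0}\mu_k$.

\begin{corollary}\label{green}
If moreover $\Gamma$ is non-amenable, Theorems~\ref{CLT} and~\ref{ASIP} hold with $-\log G(w_n)$ in place of $I_n$, with the same $h$ and $\sigma$.
\end{corollary}

\begin{theorem}\label{cutoff}
For a covering walk the limit $\sigma^2=\lim_n\sigma_n^2/n$ exists. Assume $h>0$. Then for every $\varepsilon\in(0,1)$ the random $N$-lift satisfies
$$
\max_x\left|\frac{t_x(\varepsilon)-h^{-1}\log N}{\sqrt{\log N}}-\frac{\sigma}{h^{3/2}}\,\Phi^{-1}(1-\varepsilon)\right|\longrightarrow0
$$
in probability as $N\to\infty$. If there is an $r\ge1$ with $\mu^{(r)}_{uu}(e)>0$ for all $u$, as is the case for lazy walks, then $\sigma>0$.
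\end{theorem}

\subsection{Examples}

{\bf (I) Free semigroups.} If $S$ freely generates a free group, then $I_n=-\sum_{k\le n}\log\mu(g_k)$. For uniform $\mu$ one has $\sigma=0$, so positive entropy alone does not give positive variance. For two unequal weights $I_n$ is an affine image of a binomial variable, so no exponent $\kappa>\frac12$ is possible.

\medskip\noindent
{\bf (II) Linear groups.} Condition (L) holds for all finitely generated Zariski dense subgroups of complex semisimple groups. Among them are $SL_d(\mathbb Z)$, its thin subgroups, $SL_3(\mathbb Z[t])$ and the finitely generated dense subgroups of $SO(3)$.

\medskip\noindent
{\bf (III) Rapid decay.} Condition (RD) holds for free groups~\cite{Haa}, hyperbolic groups and mapping class groups. It also holds for groups acting properly and cocompactly on $\tilde A_2$-buildings or CAT(0) cube complexes; see~\cite{Cha}. This includes the simple groups of Burger and Mozes, which are neither linear nor acylindrically hyperbolic.

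\medskip\noindent
{\bf (IV) A reducible group.} Let $\mu$ be uniform on the four affine maps $z\mapsto2^{\pm1}z+\epsilon$, $\epsilon\in\{0,1\}$, viewed as matrices in $GL_2(\mathbb Q)$. Then
$$
w_n(z)=2^{Z_n}z+\sum_{k=1}^n\epsilon_k2^{Z_{k-1}},
$$
where $Z$ is a simple random walk on $\mathbb Z$. Condition on $Z_n$ and on the maximum and minimum of $Z_0,\dots,Z_{n-1}$, and let $R_n$ be the difference of the last two. Then $w_n$ has at most $n2^{R_n}+1$ possible values. Each has probability at most $2^{-R_n}$, as one sees by fixing $Z$ and all but one of the $\epsilon_k$ on each level. Lemma~\ref{list} below gives $I_n=R_n\log2+O(\log n)$ in $L^2$. Hence $h=0$, and $I_n/\sqrt n$ converges in distribution to $\log2$ times the range of Brownian motion on $[0,1]$. This limit is not normal.

\section{Variance and higher moments}

\subsection{Some basic properties}

Let $T$ be the shift on the sequence of increments. For discrete random variables, $\PP(X|Y)$ denotes the conditional probability of the realised value of $X$ given the realised value of $Y$. Constants $C$ and $C_p$ may depend on the walk and may change from line to line.

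The {\em defect} of the information function is
$$
\Psi_{m,n}=I_m+I_n\circ T^m-I_{m+n}=-\log\PP(w_m|w_{m+n})\ge0 .
$$
All our results rest on the following estimate, which is proved in Sections~\ref{secRD} and~\ref{secL}.

\begin{proposition}\label{defect}
Assume {\rm(L)} or {\rm(RD)}. There is a $\theta\ge1$ such that, with $\Lambda_m=(1+\log m)^\theta$,
\begin{equation}\label{defectbound}
\|\Psi_{m,n}\|_p\le C_p\Lambda_m\qquad\text{for all } m,n\ge1 \text{ and } 1\le p<\infty .
\end{equation}
\end{proposition}

If $\xi\ge0$ and $\EE(e^\xi 1_{\mathcal E})\le M$ for an event $\mathcal E$ and some $M\ge1$, then $\PP(\mathcal E,\ \xi>\log M+t)\le e^{-t}$. Hence
\begin{equation}\label{expmoment}
\|\xi1_{\mathcal E}\|_p\le\log M+C_p .
\end{equation}

\begin{lemma}\label{list}
{\rm(i)} Suppose that on an event $\mathcal E$ the variable $X$ belongs to a set which is determined by $Y$ and has at most $M$ elements. Then $\|1_{\mathcal E}\log\PP(X|Y)\|_p\le\log M+C_p$.

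\noindent{\rm(ii)} If $X$ takes at most $M$ values, then $\|\log\PP(Y|X)-\log\PP(Y)\|_p\le2\log M+C_p$.
\end{lemma}

\begin{proof}
In (i) we have $\EE(1_{\mathcal E}/\PP(X|Y))\le M$, so (\ref{expmoment}) applies. The difference in (ii) equals $\log\PP(X|Y)-\log\PP(X)$, and (i) applies to both terms.
\end{proof}

The next lemma is a standard form of Kesten's criterion.

\begin{lemma}\label{kesten}
Let $\Gamma$ act on a countable set $\mathcal X$ that has no invariant mean. Then there is a $\vartheta<1$ such that $\PP(w_n\xi=\xi')\le C\vartheta^n$ for all $\xi,\xi'\in\mathcal X$ and all $n$.
\end{lemma}

\begin{proof}
It suffices to show that the contraction $M\phi=\sum_g\mu(g)\,g\phi$ of $\ell^2(\mathcal X)$ has spectral radius less than one. Otherwise there are $\lambda$ with $|\lambda|=1$ and unit vectors $\phi_j$ with $\|M\phi_j-\lambda\phi_j\|\to0$. Then
$$
\sum_g\mu(g)\|g\phi_j-\lambda\phi_j\|^2=2-2\,\mathrm{Re}\,\langle M\phi_j,\lambda\phi_j\rangle\to0 .
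$$
Thus the probability measures $|\phi_j|^2$ are asymptotically invariant under $S$, and any weak$^*$ limit point is a $\Gamma$-invariant mean.
\end{proof}

For non-amenable $\Gamma$ we can take $\mathcal X=\Gamma$. This gives $\mu_n\le C\vartheta^n$ and so $h>0$.

\subsection{The information function and rapid decay}\label{secRD}

\begin{proof}[Proof of Proposition~\ref{defect} under {\rm(RD)}]
The functions $\sqrt{\mu_k}$ are unit vectors in $\ell^2(\Gamma)$, and $\mu_m$ is supported on words of length $O(m)$. Therefore
\begin{equation}\label{RDbound}
\EE e^{\Psi_{m,n}/2}=\sum_{x,y}\sqrt{\mu_m(x)\mu_n(y)\mu_{m+n}(xy)}
=\big\langle\sqrt{\mu_m}*\sqrt{\mu_n},\sqrt{\mu_{m+n}}\big\rangle\le Cm^C .
\end{equation}
By (\ref{expmoment}) this gives (\ref{defectbound}) with $\theta=1$.
\end{proof}

\subsection{The information function on linear groups}\label{secL}

Assume (L). The identity component $\mathbf G$ of the Zariski closure of $\Gamma$ is then reductive. The group $\Gamma_0=\Gamma\cap\mathbf G$ is normal of finite index in $\Gamma$ and Zariski dense in $\mathbf G$. Fix a finite symmetric set $\mathcal C\subset\Gamma$ which contains $e$ and meets every coset of $\Gamma_0$.

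After a conjugation, a maximal torus $\mathbf T$ of $\mathbf G$ consists of diagonal matrices. Let $\mathbf U^+$ and $\mathbf U^-$ be the unipotent radicals of two opposite Borel subgroups containing $\mathbf T$. Let $\rho:\mathbf G\to GL_q(\mathbb C)$ be the irreducible representation whose highest weight is the sum of the positive roots. We use a basis of weight vectors that begins with a highest weight vector $v$, and we let the row vector $f$ be the first coordinate form. When $g\in\mathbf G$ multiplies a row or column vector of length $q$, it is understood to act through $\rho$.

We need two standard facts about reductive groups (see~\cite{Bo}). First, the highest weight is regular, so by the Bruhat decomposition every $g\in\mathbf G$ with $fgv\ne0$ has a unique {\em Gauss decomposition}
$$
g=u^-(g)\,t(g)\,u^+(g)\in\mathbf U^-\mathbf T\mathbf U^+ .
$$
It satisfies $u^-(g)v=gv/fgv$ and $fu^+(g)=fg/fgv$. Second, the orbit maps $u\mapsto uv$ on $\mathbf U^-$ and $u\mapsto fu$ on $\mathbf U^+$ are injective, and orbits of unipotent groups in affine space are closed. In characteristic zero these maps are therefore closed embeddings. So there are polynomial maps $\Pi^\pm$, with values in the $d\times d$ matrices, such that
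\begin{equation}\label{gauss}
u^-(g)=\Pi^-\!\left(\frac{gv}{fgv}\right),\qquad u^+(g)=\Pi^+\!\left(\frac{fg}{fgv}\right).
\end{equation}

Let $\mathbf G$ act on the matrix algebra $M_q(\mathbb C)$ by left multiplication through $\rho$. In each exterior power of $M_q(\mathbb C)$ choose a basis adapted to a decomposition into irreducible summands. Let $A\subset\mathbb C$ be a finitely generated ring with unit that contains
\begin{itemize}
\item the entries of all elements of $\Gamma$;
\item the coefficients of $\Pi^\pm$, and those of $\rho(g)$ written as a polynomial in the entries of $g$ and $\det g^{-1}$;
\item the entries of the changes of basis just chosen and of their inverses.
\end{itemize}
Let $K$ be its field of fractions. If $g\in\mathbf G$ has entries in $K$, then so have $\rho(g)$ and the Gauss factors of $g$.

Fix generators of $A$. An element of $A$ has {\em size at most $s$} if it is an integer polynomial in the generators of degree at most $s$ whose coefficients have absolute sum at most $e^s$. The entries of a word $g$ of length $\ell$ have size $O(\ell)$, and so have those of $\rho(g)$ if $g\in\Gamma_0$. The following lemma is proved in the Appendix.

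\begin{lemma}\label{places}
There are integers $b,b'$ and, for every large integer $\ell$, a set $\Sigma_\ell$ of at most $\ell^{b'}$ absolute values on $K$ with the following properties.

\noindent{\rm(i)} If $a\in A\setminus\{0\}$ has size at most $\ell^2$, then $\exp(-\ell^b)\le|a|\le\exp(\ell^b)$ for all $|\cdot|\in\Sigma_\ell$.

\noindent{\rm(ii)} At most $\exp(\ell^{b'})$ elements $a\in A$ satisfy $|a|\le\exp(\ell^{b+3})$ for all $|\cdot|\in\Sigma_\ell$.
\end{lemma}

We first show that the walk avoids linear subspaces. Estimates of this type are known~\cite{Ao,Br}, and the use of Furstenberg's lemma below follows~\cite{Br}. We give a proof since we need uniformity for non-symmetric walks and disconnected groups.

\begin{lemma}\label{escape}
There is a $\vartheta<1$ such that for all $\ell\ge1$, all $\gamma,\gamma'\in\Gamma$ and all proper $K$-subspaces $L\subset M_q(K)$,
$$
\PP\big(\gamma w_\ell\gamma'\in\Gamma_0,\ \rho(\gamma w_\ell\gamma')\in L\big)\le C\vartheta^\ell .
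$$
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the countable set of subspaces of $M_q(K)$ that are not $\Gamma_0$-invariant. We claim that $\mathcal X$ has no $\Gamma_0$-invariant mean.

The representation $\rho$ is trivial on the centre of $\mathbf G$, so the one-dimensional summands of the exterior powers are trivial. The Pl\"ucker vector of any $L\in\mathcal X$ thus has a non-zero component in a summand $V$ of dimension at least two. There are finitely many summands. An invariant mean on $\mathcal X$ would therefore give one on the set of $K$-points of the projective space of some such $V$.

The function $\mathrm{tr}(g|V)\,\mathrm{tr}(g^{-1}|V)$ is not constant on the connected group $\mathbf G$, because $V$ has at least two weights. So it takes infinitely many values on $\Gamma_0$, all in $A$. By~\cite[Lemma~2.1]{BGe}, for any infinite subset of a finitely generated integral domain there is an embedding of the domain into a local field $\mathsf k$ under which the subset is unbounded. For such an embedding the image of $\Gamma_0$ in $PGL(V_{\mathsf k})$ is not relatively compact. The mean yields an invariant probability measure on the compact projective space of $V_{\mathsf k}$.

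Furstenberg's lemma~\cite[Section~3.2]{Zi} says that the stabiliser of such a measure is either compact or has a subgroup of finite index that preserves a non-zero proper subspace. But subgroups of finite index of $\Gamma_0$ are Zariski dense in $\mathbf G$, so by Burnside's theorem they span the full matrix algebra of $V$. This contradiction proves the claim.

The induced $\Gamma$-set $\Gamma\times_{\Gamma_0}\mathcal X$ consists of finitely many copies of $\mathcal X$, permuted transitively, so it has no invariant mean either. Lemma~\ref{kesten}, applied to the points $[\gamma',L']$ and $[\gamma^{-1},L]$, gives a $\vartheta_0<1$ with
\begin{equation}\label{coset}
\PP\big(\gamma w_\ell\gamma'\in\Gamma_0,\ \gamma w_\ell\gamma'L'=L\big)\le C\vartheta_0^\ell\qquad(L,L'\in\mathcal X).
\end{equation}

For $j<q^2$ let $p_j(\ell)$ be the supremum of the probability in the lemma over $\gamma,\gamma'$ and $\dim L\le j$. It is non-increasing in $\ell$, and $p_0=0$. A proper invariant subspace is a left ideal and contains no invertible matrix. So let $L\in\mathcal X$ have dimension at most $j$.

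For $c\in\mathcal C$ put $x=\gamma w_\ell c^{-1}$ and $y=cw_\ell^{-1}w_{2\ell}\gamma'$. If $\gamma w_{2\ell}\gamma'\in\Gamma_0$, then $x,y\in\Gamma_0$ for some $c$. For fixed $c$ the variables $x$ and $y$ are independent. With an independent copy $x'$ of $x$, the Cauchy--Schwarz inequality gives
\begin{align*}
\PP\big(x,y\in\Gamma_0,\ \rho(y)\in x^{-1}L\big)^2
&\le\PP\big(x,x',y\in\Gamma_0,\ \rho(y)\in x^{-1}L\cap x'^{-1}L\big)\\
&\le C\vartheta_0^\ell+p_{j-1}(\ell).
\end{align*}
Indeed, either the two subspaces coincide and (\ref{coset}) applies, or their intersection has dimension less than $j$. Hence
$$
p_j(2\ell)\le|\mathcal C|\big(C\vartheta_0^\ell+p_{j-1}(\ell)\big)^{1/2},
$$
and the lemma follows by induction on $j$.
\end{proof}

As in the work of Bourgain and Gamburd~\cite{BGa}, a Liouville inequality turns this exact statement into an approximate one. For a given absolute value, $\|\cdot\|$ denotes the largest absolute value of an entry of a vector or matrix.

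\begin{lemma}\label{transversal}
Let $\ell$ be large, $m\ge\ell$ and $\varepsilon=\exp(-\ell^{b+2})$. Put $x=cw_m$, where $c\in\mathcal C$ is a function of $w_m$ chosen so that $x\in\Gamma_0$. Then for every absolute value in $\Sigma_\ell$ and every $\zeta\in K^q$,
$$
\PP\big(|fx\zeta|<\varepsilon\|fx\|\,\|\zeta\|\big)+\PP\big(|fxv|<\varepsilon\|xv\|\big)\le C\vartheta^\ell .
$$
\end{lemma}

\begin{proof}
Fix $c_1,c_2\in\mathcal C$, a non-zero row vector $\phi$ and a non-zero column vector $\eta$ over $K$. Let $\mathcal B$ be the set of possible values $g\in\Gamma_0$ of $c_1w_\ell c_2$ for which
$$
|\phi g\eta|<\exp(-\ell^{b+1})\|\phi\|\,\|\eta\|.
$$
Suppose that $\rho(\mathcal B)$ contains a basis of $M_q(K)$. By Cramer's rule each matrix unit is a linear combination of this basis whose coefficients are quotients of elements of size $O(\ell)$. By Lemma~\ref{places}(i) the coefficients are at most $\exp(2\ell^b)$ in absolute value. Hence
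$$
\|\phi\|\,\|\eta\|=\max_{i,j}|\phi_i\eta_j|\le q^2\exp(2\ell^b-\ell^{b+1})\|\phi\|\,\|\eta\|,
$$
which is false for large $\ell$. So $\rho(\mathcal B)$ lies in a proper subspace, and Lemma~\ref{escape} gives $\PP(c_1w_\ell c_2\in\mathcal B)\le C\vartheta^\ell$, uniformly in $\phi$ and $\eta$.

For the first probability write $x=x_1g$, where $x_1=cw_{m-\ell}c_1^{-1}$ and $g=c_1w_{m-\ell}^{-1}w_m$ lie in $\Gamma_0$. For each of the finitely many pairs $(c,c_1)$, condition on the first $m-\ell$ increments and apply the above with $\phi=fx_1$ and $\eta=\zeta$. Since $\|fx\|\le q\exp(\ell^b)\|\phi\|$, the bound follows.

For the second probability write in the same way $x=gx_2$ with $g=cw_\ell c_2$. Condition on the last $m-\ell$ increments, take $\phi=f$ and $\eta=x_2v$, and use $\|xv\|\le q\exp(\ell^b)\|\eta\|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{defect} under {\rm(L)}]
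Since $w_m$ takes at most $|S|^m$ values, Lemma~\ref{list}(i) gives
\begin{equation}\label{apriori}
\|\Psi_{m,n}\|_p\le C_pm .
\end{equation}
We may therefore assume that $m$ is large. Put $\ell=\lceil\log^2m\rceil$ and $\varepsilon=\exp(-\ell^{b+2})$. Let
$$
x=cw_m,\qquad y=w_m^{-1}w_{m+n}c',\qquad z=xy=cw_{m+n}c' .
$$
Here $c,c'\in\mathcal C$ are functions of $w_m$ and of $w_m^{-1}w_{m+n}$ respectively, chosen so that $x,y\in\Gamma_0$. Thus $x$ and $y$ are independent. Let $\mathcal E$ be the event that for all absolute values in $\Sigma_\ell$
\begin{equation}\label{good}
|fxv|\ge\varepsilon\max(\|fx\|,\|xv\|),\qquad |fxyv|\ge\varepsilon\|fx\|\,\|yv\| .
\end{equation}
Lemma~\ref{transversal} with $\zeta=v$ and with $\zeta=yv$ shows that $\PP(\mathcal E^c)\le C\ell^{b'}\vartheta^\ell$. This decays faster than any power of $m$. By (\ref{apriori}) and the Cauchy--Schwarz inequality, $\|\Psi_{m,n}1_{\mathcal E^c}\|_p\le C_p$. By Lemma~\ref{list}(i) it remains to show that on $\mathcal E$ a given value of $w_{m+n}$ is compatible with at most $\exp(\ell^{O(1)})$ values of $w_m$.

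\medskip\noindent{\bf (A) A formula for $x$.} Call an invertible matrix over $K$ {\em moderate} if it and its inverse have norm at most $\exp(O(\ell^{b+2}))$ for all absolute values in $\Sigma_\ell$. The inverse of a unipotent matrix is a fixed polynomial in that matrix. So on $\mathcal E$ the matrices $u^\pm(x)$ and $\rho(u^+(x))$ are moderate, by (\ref{gauss}), (\ref{good}) and Lemma~\ref{places}(i).

Put $y_1=u^+(x)y$. Since $|fxv|\le\|fx\|$,
$$
|fy_1v|=\frac{|fxyv|}{|fxv|}\ge\varepsilon\|yv\|,\qquad \|y_1v\|\le q\,\|\rho(u^+(x))\|\,\|yv\| .
$$
Hence $y_1$ has a Gauss decomposition, and $u^-(y_1)$ is moderate by (\ref{gauss}). Now $z=u^-(x)t(x)y_1$ and $\mathbf T$ normalises $\mathbf U^-$. Uniqueness of the decomposition gives
$$
u^-(z)=u^-(x)\,t(x)\,u^-(y_1)\,t(x)^{-1}.
$$
Consequently
\begin{equation}\label{recover}
x=u^-(z)\,t(x)\,R,\qquad\text{where } R=u^-(y_1)^{-1}u^+(x)\text{ is moderate.}
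\end{equation}

\noindent{\bf (B) Counting.} The matrices $x^{\pm1}$ have norm at most $\exp(O(m\ell^b))$. The diagonal entries of $t(x)=u^-(x)^{-1}xu^+(x)^{-1}$ therefore satisfy $\log|t_{ii}(x)|=O(m\ell^{b+2})$. To an outcome in $\mathcal E$ attach the {\em label} consisting of $c$, $c'$ and the integers $\lfloor\log|t_{ii}(x)|\rfloor$, for all $i\le d$ and all absolute values in $\Sigma_\ell$. There are at most $\exp(O(\ell^{b'}\log m))=\exp(\ell^{O(1)})$ labels.

Two outcomes in $\mathcal E$ with the same $w_{m+n}$ and the same label have the same $z$. By (\ref{recover}) their first factors $x$ and $\tilde x$ satisfy
$$
x^{-1}\tilde x=R^{-1}\,t(x)^{-1}t(\tilde x)\,\tilde R .
$$
The diagonal factor has norm at most $\exp(1)$. Thus $\|x^{-1}\tilde x\|\le\exp(\ell^{b+3})$ for all absolute values in $\Sigma_\ell$. The entries of $x^{-1}\tilde x\in\Gamma$ belong to $A$, so by Lemma~\ref{places}(ii) there are at most $\exp(d^2\ell^{b'})$ possibilities for this matrix. Multiplying by the number of labels gives the required count.
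\end{proof}

\subsection{Entropy and higher order moments}\label{secblocks}

For use in Section~\ref{seclifts}, we prove the next two results in a slightly wider setting. Let $(\omega_k)$ be a stationary, irreducible and aperiodic Markov chain on a finite set, with shift $T$. Let $I_n\ge0$ be a function of $\omega_1,\dots,\omega_n$, with $I_0=0$. We assume that the defects are non-negative and satisfy (\ref{defectbound}). For a random walk, $\omega_k=g_k$.

Splitting off $k$ blocks of length $m$ gives $kH_m-Ck\Lambda_m\le H_{km}\le kH_m$. Hence
\begin{equation}\label{entropy}
0\le H_m-mh\le C\Lambda_m .
\end{equation}

If $F$ is a centred function of $\omega_1,\dots,\omega_m$ and $p\ge2$, then, with $C_p$ independent of $m$,
\begin{equation}\label{burkholder}
\Big\|\sum_{j<k}F\circ T^{jm}\Big\|_p\le C_p\sqrt k\,\|F\|_p .
\end{equation}
Indeed, geometric ergodicity bounds $F^*=\sum_{j\ge0}\EE(F\circ T^{jm}|\omega_0)$ by $C\|F\|_1$. The variables $(F-F^*+F^*\circ T^m)\circ T^{jm}$ are martingale differences, and Burkholder's inequality applies.

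\begin{lemma}\label{blocks}
Let $p\ge2$. Then $\|J_n\|_p\le C_p\sqrt n$. If $n=km+r$ with $k,m\ge1$ and $r\ge0$, then
$$
\Big\|J_n-\sum_{j<k}J_m\circ T^{jm}\Big\|_p\le C_p\big(\sqrt k\,\Lambda_m+\sqrt r\big).
$$
\end{lemma}

\begin{proof}
Let first $r=0$ and $k=2^i$, and write $\bar\Psi=\Psi-\EE\Psi$. Repeated halving shows that the difference equals
$$
-\sum_{l<i}\ \sum_{j<2^{i-l-1}}\bar\Psi_{2^lm,2^lm}\circ T^{2^{l+1}mj}.
$$
We have $\Lambda_{2^lm}\le(1+l)^\theta\Lambda_m$. By (\ref{defectbound}) and (\ref{burkholder}) the norm of the difference is at most
$$
C_p\sum_l2^{(i-l)/2}(1+l)^\theta\Lambda_m\le C_p2^{i/2}\Lambda_m.
$$

For general $k$ and $r=0$, split off blocks of lengths $2^im$ according to the binary expansion of $k$. Each block, together with the defect at its right end, contributes at most $C_p2^{i/2}\Lambda_m$. The total is at most $C_p\sqrt k\,\Lambda_m$.

The case $m=1$, $r=0$ and (\ref{burkholder}) give $\|J_n\|_p\le C_p\sqrt n$. Finally, for $r>0$,
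$$
\|J_n-J_{km}\|_p\le\|J_r\|_p+C_p\Lambda_{km}\le C_p\big(\sqrt r+\sqrt k\,\Lambda_m\big).\qedhere
$$
\end{proof}

\subsection{The variance}

\begin{proposition}\label{variance}
In the setting of Section~\ref{secblocks} the limit $\sigma^2=\lim_n\sigma_n^2/n$ exists and is finite. Moreover $(I_n-nh)/\sqrt n$ converges in distribution to the centred normal law with variance $\sigma^2$, also conditionally on any value of $\omega_1$. If the $\omega_k$ are independent, then $|\sigma_n-\sigma\sqrt n|\le C\Lambda_n$.
\end{proposition}

\begin{proof}
Fix $m$. The sum $n^{-1/2}\sum_{j<\lfloor n/m\rfloor}J_m\circ T^{jm}$ is a normalised additive functional of the finite irreducible chain of $m$-blocks. Its variance therefore tends to a limit $s_m^2$, and from any initial state it is asymptotically normal with that variance. By Lemma~\ref{blocks} its $L^2$-distance from $J_n/\sqrt n$ has upper limit at most $\delta_m=C\Lambda_m/\sqrt m$.

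Thus all limit points of $\sigma_n/\sqrt n$ lie within $\delta_m$ of $s_m$. As $\delta_m\to0$, the limit $\sigma$ exists and $|\sigma-s_m|\le\delta_m$. Letting $n\to\infty$ and then $m\to\infty$ gives the normal limit of $J_n/\sqrt n$. Conditioning on $\omega_1$ increases $L^2$-norms by a bounded factor only, and (\ref{entropy}) allows us to centre at $nh$. In the independent case $s_m=\sigma_m/\sqrt m$, which gives the last assertion.
\end{proof}

\section{Proof of Theorem~\ref{CLT} (Central Limit Theorem)}

Part (I) follows from Propositions~\ref{defect} and~\ref{variance}.

\medskip\noindent{\bf Proof of (II).} Since $h>0$ we have $\alpha<1$. Write $\mu_r=\alpha\delta_e+(1-\alpha)\mu'$. At multiples of $r$ the walk can be generated by tossing a coin: it rests with probability $\alpha$ and otherwise makes a $\mu'$-step. Let $X$ be the number of $\mu'$-steps among the first $n$, and let $H'_j$ and $h'$ be the entropies of the $\mu'$-walk.

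Put $I^*=-\log\PP(w_{rn}|X)$. Then $\EE(I^*|X)=H'_X$, and $\|I_{rn}-I^*\|_2=O(\log n)$ by Lemma~\ref{list}(ii). Taking expectations gives $rh=(1-\alpha)h'$.

The difference $H'_{j+1}-H'_j$ is the mutual information between the positions of the $\mu'$-walk at times $1$ and $j+1$. It is non-increasing in $j$ by the Markov property, so it is at least $h'$. Thus $|H'_i-H'_j|\ge h'|i-j|$ for all $i,j$, and
$$
\var I^*\ge\var H'_X\ge h'^2\var X=h'^2n\alpha(1-\alpha).
$$
Dividing by $rn$ and letting $n\to\infty$ gives the stated bound. If $S$ generates $\Gamma$ as a semigroup, then $\mu_r(e)>0$ for some $r$. If $\Gamma$ is non-amenable, then $h>0$ by Lemma~\ref{kesten}.

\medskip\noindent{\bf Proof of (III).} We use a Berry--Esseen bound with pseudomoments, in the manner of Zolotarev, and improve the exponent by iteration.

\medskip\noindent{\bf (A)} Let $F$ be a distribution function with mean $0$, variance $1$ and characteristic function $\varphi$. Assume that
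$$
\int(1+x^2)|F(x)-\Phi(x)|\,dx\le\delta\le\tfrac1{10}.
$$
The first two moments of $F$ and $\Phi$ agree, so integration by parts gives $|\varphi(t)-e^{-t^2/2}|\le\delta\min(|t|,|t|^3)$. Hence $|\varphi(t)|\le e^{-t^2/4}$ for $|t|\le1$, and $|\varphi(t)|\le\frac34$ for $1\le|t|\le1/(10\delta)$. For $|t|\le1$ it follows that
$$
|\varphi(t)^k-e^{-kt^2/2}|\le k\delta|t|^3e^{-(k-1)t^2/4}.
$$
Apply Esseen's smoothing inequality with cutoff $\sqrt k/(10\delta)$. It shows that the Kolmogorov distance from $\Phi$ of the normalised sum of $k\ge2$ independent variables with law $F$ is at most
\begin{equation}\label{esseen}
C\left(\frac{\delta}{\sqrt k}+\Big(\frac34\Big)^k\log\frac1\delta\right).
\end{equation}

\noindent{\bf (B)} Let $F_n$ be the distribution function of $J_n/\sigma_n$ and put $\Delta_n=\sup|F_n-\Phi|$. By part (I), $\Delta_n\to0$. By Lemma~\ref{blocks}, $|F_n(x)-\Phi(x)|\le\min(\Delta_n,C_p|x|^{-p})$ for every $p$. So for every $\epsilon>0$
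$$
\int(1+x^2)|F_n-\Phi|\,dx=O(\Delta_n^{1-\epsilon}).
$$

Call $a\in[0,\frac12)$ {\em admissible} if $\Delta_n=O(n^{-a+\epsilon})$ for all $\epsilon>0$. Clearly $0$ is admissible. Given an admissible $a$, put
$$
k=\lceil n^{1-1/(2-2a)}\rceil,\qquad m=\lfloor n/k\rfloor,\qquad Y=\frac1{\sigma_m\sqrt k}\sum_{j<k}J_m\circ T^{jm}.
$$
Then $k$ is of order $m^{1-2a}$. For large $n$ we can use (\ref{esseen}) with $\delta=\min(\frac1{10},m^{-a+\epsilon})$. The Kolmogorov distance of $Y$ from $\Phi$ is therefore $O(m^{-1/2+\epsilon})$.

Since $n-km<k$, the error in Lemma~\ref{blocks} is at most $C_p\sqrt k\,\Lambda_m$. With $p=2$ this also bounds $|\sigma_n-\sigma_m\sqrt k|$. Hence $\|J_n/\sigma_n-Y\|_p\le C_p\Lambda_m/\sqrt m$ for all $p$. Markov's inequality with large $p$ now gives $\Delta_n=O(m^{-1/2+\epsilon})$. Thus $1/(4-4a)$ is admissible.

\medskip\noindent{\bf (C)} The admissible exponents $0,\frac14,\frac13,\frac38,\dots$ produced in this way tend to $\frac12$. By (\ref{entropy}) and Proposition~\ref{variance}, replacing $H_n$ by $nh$ and $\sigma_n$ by $\sigma\sqrt n$ adds an error $O(\Lambda_n/\sqrt n)$.\qed

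\section{Proof of Theorem~\ref{ASIP} (Invariance Principle)}

Put $n_k=\sum_{j\le k}j^2$ and $X_j=J_{j^2}\circ T^{n_{j-1}}$. The $X_j$ are independent and centred. By Lemma~\ref{blocks} and Proposition~\ref{variance},
$$
\EE X_j^4=O(j^4),\qquad \EE X_j^2=\sigma^2j^2+O(j\Lambda_j^2).
$$
Let $n_k\le n<n_{k+1}$, so that $k$ is of order $n^{1/3}$. Splitting off the first $k$ blocks produces $k$ defects and a remaining block of length at most $(k+1)^2$. By (\ref{defectbound}), (\ref{entropy}) and Lemma~\ref{blocks},
$$
\Big\|I_n-nh-\sum_{j\le k}X_j\Big\|_p\le C_p\,n^{1/3}\Lambda_n .
$$
As $p$ is arbitrary, the Borel--Cantelli lemma shows that this difference is almost surely $O(n^{1/3+\epsilon})$ for every $\epsilon>0$.

We now use the Skorokhod embedding (see~\cite{HH}). After enlarging the probability space,
$$
\sum_{j\le k}X_j=W(\tau_1+\dots+\tau_k),
$$
where the $\tau_j\ge0$ are independent, $\EE\tau_j=\EE X_j^2$ and $\EE\tau_j^2\le C\,\EE X_j^4$. By Kolmogorov's criterion, $\sum_{j\le k}(\tau_j-\EE\tau_j)=O(k^{5/2+\epsilon})$ almost surely. Hence
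$$
\tau_1+\dots+\tau_k=\sigma^2n+O(n^{5/6+\epsilon}).
$$
The Gaussian tail bound for the maximum of $W$ and the Borel--Cantelli lemma then give $W(\tau_1+\dots+\tau_k)=W(\sigma^2n)+O(n^{5/12+\epsilon})$ almost surely.\qed

\begin{proof}[Proof of Corollary~\ref{green}]
The variable $\xi_n=I_n+\log G(w_n)$ is non-negative. By Lemma~\ref{kesten},
$$
\EE e^{\xi_n}=\sum_{x\in S^n}G(x)\le\sum_{k\ge0}\min\big(1,C|S|^n\vartheta^k\big)=O(n).
$$
Thus $\xi_n=O(\log n)$ in every $L^p$ and almost surely. An error of this size affects none of the assertions.
\end{proof}

\section{Proof of Theorem~\ref{cutoff} (Cutoff profile)}\label{seclifts}

{\bf (A) The covering walk.} Take $\omega_k=(u_{k-1},w_{k-1}^{-1}w_k,u_k)$. The defects are again non-negative. Since $\mathbb F$ has rapid decay, we get as in (\ref{RDbound})
$$
\EE e^{\Psi_{m,n}/2}=\sum_{u,v,v'}\pi_u\Big\langle\sqrt{\mu^{(m)}_{uv}}*\sqrt{\mu^{(n)}_{vv'}},\sqrt{\mu^{(m+n)}_{uv'}}\Big\rangle\le Cm^C .
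$$
So Proposition~\ref{variance} applies. It gives the existence of $\sigma$ and the CLT under each measure $\PP_u=\PP(\,\cdot\,|u_0=u)$.

If $\mu^{(r)}_{uu}(e)\ge\alpha$ for all $u$ and some $\alpha\in(0,1)$, write $\mu^{(r)}=\alpha\,\mathrm{Id}+(1-\alpha)\mu'$. The projection of $\mu'$ to $B$ preserves $\pi$. The proof of Theorem~\ref{CLT}(II), with all probabilities inside logarithms and all entropies conditioned on $u_0$, then gives $\sigma>0$.

\medskip\noindent{\bf (B) Lower bound.} Put $L=\log N$ and fix a starting state $x=(u,i)$. At most $N/L$ pairs $(v,g)$ satisfy $\mu^{(t)}_{uv}(g)\ge L/N$. The corresponding states $(v,ig)$ have total stationary measure at most $1/L$. Hence for every choice of the permutations
\begin{equation}\label{lower}
d_x(t)\ge\PP_u(I_t\le L-\log L)-1/L .
\end{equation}

\noindent{\bf (C) Upper bound.} As in~\cite{BL}, we combine rapid decay with norm estimates for the permutation representation. For a finitely supported function $a$ on $\mathbb F$, let $\lambda(a)$ be the convolution operator on $\ell^2(\mathbb F)$. Let $\lambda_N(a)$ be the operator that $a$ induces on the functions of sum zero on $\{1,\dots,N\}$.

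We use the effective strong convergence theorem of Chen, Garza-Vargas, Tropp and van Handel~\cite[Section~3]{CGTV} in the following form. If $a$ is self-adjoint, is supported on words of length at most $R$ and has $\|a\|_1\le1$, then for $0<\epsilon<1$
\begin{equation}\label{strong}
\PP\big(\|\lambda_N(a)\|>\|\lambda(a)\|+\epsilon\big)\le\frac CN\Big(\frac R\epsilon\Big)^8\Big(1+\log\frac1\epsilon\Big),
\end{equation}
where $C$ depends only on the rank of $\mathbb F$.

Let $m=\lceil L^{2/3}\rceil$. For $l\le m$ and $u,v\in B$, cut $\mu^{(l)}_{uv}$ into pieces: the piece of {\em level} $j$ is its restriction to the set where $e^{-j-1}<\mu^{(l)}_{uv}\le e^{-j}$. Only levels $0\le j\le Cm$ occur, so there are $O(m^2)$ pieces in all. A piece $a$ of level $j$ has $\|a\|_2^2\le e^{-j}$, and rapid decay gives $\|\lambda(a)\|\le Cm^Ce^{-j/2}$.

Apply (\ref{strong}) to each $a^**a$ with $\epsilon=e^{-j-1}$. With probability at least $1-e^{O(m)}/N\to1$, all pieces satisfy
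\begin{equation}\label{pieces}
\|\lambda_N(a)\|\le m^Ce^{-j/2}.
\end{equation}
Assume this from now on.

Let $t\le2L/h$, and divide the time interval into $k=O(L^{1/3})$ blocks of length at most $m$. Decompose the law of the lifted chain at time $t$ according to the states in $B$ at the ends of the blocks and the levels $j_1,\dots,j_k$ of the blocks. This gives at most $(Cm)^k$ measures. Each is carried by one fibre $\{v\}\times\{1,\dots,N\}$ and is obtained by applying $k$ pieces in succession to a point mass.

Replace each of these measures by the uniform measure of the same mass on its fibre. By (\ref{pieces}) this changes it in $\ell^1$ by at most
$$
\sqrt N\,m^{Ck}e^{-(j_1+\dots+j_k)/2}.
$$
For the measures with $j_1+\dots+j_k\ge L+L^{2/5}$ the changes add up to at most
$$
\exp\big(O(L^{1/3}\log L)-\tfrac12L^{2/5}\big)=o(1).
$$
By subadditivity $I_t\le j_1+\dots+j_k+k$. So for large $N$ the remaining measures have total mass at most $\PP_u(I_t\le L+2L^{2/5})$, and their replacement costs at most this amount in total variation.

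After all replacements we have the product of $P^t(u,\cdot)$ and the uniform measure, and $P^t(u,\cdot)\to\pi$. Therefore, uniformly in $x$ and in $L/(2h)\le t\le2L/h$,
\begin{equation}\label{upper}
d_x(t)\le\PP_u(I_t\le L+2L^{2/5})+o(1).
\end{equation}

\noindent{\bf (D) Conclusion.} Let $t=\lfloor L/h+s\sqrt L\rfloor$. If $\sigma>0$, then by (A) the right hand sides of (\ref{lower}) and (\ref{upper}) both tend to $\Phi(-sh^{3/2}/\sigma)$. If $\sigma=0$, they tend to $1$ for $s<0$ and to $0$ for $s>0$. Since $d_x(t)$ is non-increasing in $t$, the theorem follows.\qed

\section{Appendix (Absolute values)}

We prove Lemma~\ref{places}. The field $K$ is an extension of finite degree $\nu$ of a field $K_0=\mathbb Q(t_1,\dots,t_s)$, where $s\ge0$ and the $t_i$ are algebraically independent. Fix a basis of $K$ over $K_0$. Let $Q\in\mathbb Z[t]=\mathbb Z[t_1,\dots,t_s]$ be a common denominator for the matrices of multiplication by the generators of $A$. The characteristic polynomial $\chi_a$ of multiplication by $a\in A$ then has coefficients in $\mathbb Z[t,1/Q]$.

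Put $b=3s+3$, $D=\ell^{b+3}$ and $M_i=\exp(\ell^{3i})$. In each interval $[M_i,2M_i]$, $1\le i\le s$, choose a set $\mathcal T_i$ of $D^2$ points at mutual distance at least one. Do this so that all the chosen numbers are algebraically independent. Consider the following absolute values on $K_0$:
\begin{itemize}
\item[(a)] $|\beta|=\exp(-\mathrm{ord}_{\mathfrak p}\beta)$, for each prime factor $\mathfrak p$ of $Q$ in $\mathbb Z[t]$;
\item[(b)] $|\beta|=\exp(\deg\beta)$, where $\deg$ is the total degree;
\item[(c)] $|\beta|=|\beta(\tau)|$, for each $\tau\in\mathcal T_1\times\dots\times\mathcal T_s$. For $s=0$ this is the usual absolute value.
\end{itemize}
Let $\Sigma_\ell$ consist of all their extensions to $K$. Each has at most $\nu$ extensions, so $|\Sigma_\ell|\le\ell^{O(1)}$.

\medskip\noindent{\bf Proof of (i).} If $a$ has size at most $\ell^2$, each coefficient of $\chi_a$ is a quotient of two polynomials in $\mathbb Z[t]$ of degree $O(\ell^2)$ whose coefficients have absolute sum $\exp(O(\ell^2))$. Let $R\ne0$ be such a polynomial. In cases (a) and (b) we have $\log|R|=O(\ell^2)$.

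In case (c) order the monomials lexicographically, with $t_s$ most significant. Because $\log M_i=\ell^3\log M_{i-1}$, at the point $\tau$ the leading monomial of $R$ exceeds each of the others by a factor of at least $\exp(\ell^3/2)$. For large $\ell$ this gives
$$
\tfrac12\le|R(\tau)|\le\exp(O(\ell^{3s+2})).
$$
In all cases, then, the non-zero coefficients $\beta$ of $\chi_a$ satisfy $\log|\beta|=O(\ell^{3s+2})$. A non-zero $a$ is a root of the monic polynomial $\chi_a$, whose constant term is non-zero. Cauchy's bound for the roots of a polynomial, applied to $a$ and to $1/a$, gives $\log|a|=O(\ell^{3s+2})$. This proves (i) for large $\ell$.

\medskip\noindent{\bf Proof of (ii).} Suppose $a\in A$ and $|a|\le e^D$ throughout $\Sigma_\ell$. Fix one of the absolute values (a)--(c). The roots of $\chi_a$ in an algebraic closure of the completion of $K_0$ are the images of $a$ under the $K_0$-embeddings of $K$. Each embedding induces a member of $\Sigma_\ell$. So every coefficient $\beta$ of $\chi_a$ satisfies $|\beta|\le2^\nu e^{\nu D}\le e^{2\nu D}$.

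By (a), $R=Q^{2\nu D}\beta$ belongs to $\mathbb Z[t]$. By (b), its degree is $O(D)$, which is less than $D^2$ for large $\ell$. By (c), $|R(\tau)|\le\exp(\ell^{O(1)})$ on the grid $\mathcal T_1\times\dots\times\mathcal T_s$. The Lagrange basis polynomials of $\mathcal T_i$ have coefficients of absolute sum at most $(1+2M_i)^{D^2}$. Interpolation therefore bounds the coefficients of $R$ by $\exp(\ell^{O(1)})$.

These coefficients are integers and there are $\ell^{O(1)}$ of them. This leaves $\exp(\ell^{O(1)})$ possibilities for $R$, and hence for $\chi_a$. Each $\chi_a$ has at most $\nu$ roots, which proves (ii).\qed

\end{document}
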